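\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Act}{\operatorname{Act}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\WM}{\operatorname{WM}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ub}{\mathbb U}
\newcommand{\Nb}{\mathbb N}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Cb}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title[Completeness and turbulence]{Completeness, turbulence, and conjugacy of actions on the hyperfinite II$_1$ factor}
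\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every noncompact second countable locally compact group $G$, conjugacy of actions of $G$ on the hyperfinite II$_1$ factor $R$ is a complete orbit equivalence relation. This holds already for free actions whose Koopman representation is an infinite multiple of the regular representation, and in particular for automorphisms with countable Lebesgue spectrum. We also prove that the conjugation action on the space of $G$-actions on $R$ is generically turbulent whenever $G$ does not have property T.
\end{abstract}

\maketitle

\section{Introduction}

Many classification problems in analysis can be phrased as equivalence relations on standard Borel spaces, and this makes it possible to compare them. A relation $E$ is \emph{Borel reducible} to a relation $F$ if there is a Borel map under which two points are $E$-equivalent exactly when their images are $F$-equivalent. Among the orbit equivalence relations of Borel actions of Polish groups there is one to which all the others reduce, and any relation bireducible with it is called a \emph{complete orbit equivalence relation} (see \cite{Gao}). Examples are isometry of Polish metric spaces \cite{GK}, isomorphism of separable $C^*$-algebras \cite{Sab}, and homeomorphism of compact metric spaces \cite{Zie}. Isomorphism of countable graphs lies strictly lower, although it is already a complete analytic set of pairs. The relations which reduce to it are said to be \emph{classifiable by countable structures}, and the standard obstruction to such a classification is Hjorth's turbulence \cite{Hj}.

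Let $G$ be a second countable locally compact group. Its continuous actions on the hyperfinite II$_1$ factor $R$ form a Polish space $\Act(G,R)$ under pointwise $\|\cdot\|_2$-convergence, uniform on compact subsets of $G$. Conjugacy is the orbit equivalence relation of $\Aut(R)$ on this space. An action $\alpha$ is \emph{free} if $\alpha_s$ is outer for all $s\neq e$, and its \emph{Koopman representation} $\kappa_{\alpha,0}$ is the representation on $L^2(R)\ominus\Cb 1$. The coarser relation of cocycle conjugacy is often trivial. It has a single class of free actions when $G$ is countable and amenable \cite{Con75,Oc}, and a single class of outer flows with full Connes spectrum \cite{HM}. Conjugacy itself is understood for some special families. For instance, Nicoara and Popa recently classified the Connes--St{\o}rmer Bernoulli shifts by entropy \cite{NP}.

In the opposite direction, Kerr, Li, and Pichot \cite[Thms.\ 4.4 and 4.5]{KLP} considered weakly mixing actions, on $R$ or on a probability space, for which $\kappa_{\alpha,0}$ is weakly contained in the regular representation $\lambda_G$. They showed that these are not classifiable by countable structures in three cases: $G$ is countably infinite; $G$ is nonamenable with uncountable reduced dual; or $G$ is amenable and the isolated points of its dual are not dense. Their invariant is the Koopman representation. The method therefore misses noncompact groups with countable dual, such as Fell's example. It also cannot show that conjugacy is non-Borel, because unitary equivalence of representations is Borel \cite{HT}. The nonclassifiability was extended to automorphisms of McDuff factors in \cite{KLuP}. Gardella and Lupini showed that conjugacy is non-Borel for actions on UHF algebras of infinite type by countable groups having an infinite subgroup with relative property T \cite{GL1}. For ergodic actions on a probability space, non-Borelness was proved for $\Zb$ in \cite{FRW}, for countable nonamenable groups in \cite{GL2}, and for indicable groups in \cite{FW25}. Sabok conjectured completeness for measure-preserving transformations \cite{Open}.

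Our main result, Theorem~\ref{T-complete}, determines the exact complexity of conjugacy on $R$ for every group that has a weakly mixing action. \emph{If $G$ is noncompact, then conjugacy of $G$-actions on $R$ is a complete orbit equivalence relation, and this is witnessed by free actions with $\kappa_{\alpha,0}\cong\lambda_G^{\oplus\Nb}$.} No assumption is made on amenability, discreteness, or the dual of $G$. The actions we construct are mixing, they are all unitarily equivalent, and they all agree on a Cartan subalgebra. When $G$ is countable and amenable, or $G=\Rb$, they also lie in one cocycle conjugacy class.

The invariant which replaces the spectrum is asymptotic commutation. We build $R$ from a Poisson process of marked points in $G$, and we make the operators attached to two points commute or anticommute according to their marks and their relative position. Signs of this kind go back to the binary shifts of Powers \cite{Pow}, and the untwisted algebra is a concrete form of a noncommutative Poisson algebra (compare \cite{CJ}). A rule for the signs which recurs at infinitely many scales in $G$ can be read off from the conjugacy class. On the other hand, a change of rules that is summable over the scales can be undone by a Jordan--Wigner transformation. To exploit this we restate a complete orbit equivalence relation as isomorphism of countable structures subject to one summability condition. That step uses a median graph covering the Urysohn space. It is a nonlinear analogue of the presentation of a separable Banach space as a quotient of $\ell^1$, which Gao and Pestov applied to abelian Polish groups \cite{GP}.

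Asymptotic commutation also improves the turbulence theorem of Kerr, Li, and Pichot. Following Foreman and Weiss \cite{FW}, they used entropy to prove that the orbits in $\Act(G,R)$ are meager when $G$ is countably infinite and amenable \cite[Lemma 5.9 and Thm.\ 5.14]{KLP}. In Theorem~\ref{T-turb} we obtain meagerness of orbits, and hence generic turbulence, for every $G$ without property T.

Two cases are not settled here. Our invariant is trivial on commutative algebras, so we do not obtain the analogue of Theorem~\ref{T-complete} for actions on a probability space. We also do not decide whether Theorem~\ref{T-turb} holds for noncompact groups with property T.

Section~\ref{S-coding} carries out the coding of closed subsets of the Urysohn space and does not involve $G$. Section~\ref{S-Poisson} constructs the actions and computes their asymptotic commutation. Completeness is proved in Section~\ref{S-complete} and generic turbulence in Section~\ref{S-turb}. Throughout, $\Nb=\{0,1,2,\dots\}$ and $\sd$ denotes symmetric difference.

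\section{Closed subsets of the Urysohn space}\label{S-coding}

Let $\Ub$ be the Urysohn space. Replacing its metric $d$ by $d/(1+d)$ changes neither the closed sets nor the isometries, so we assume $d<1$. We set $d(u,\emptyset)=1$. Write $F(\Ub)$ for the standard Borel space of closed subsets of $\Ub$, on which the functions $Y\mapsto d(u,Y)$ are Borel. Write $Y\sim Y'$ if $Y'=\phi(Y)$ for some surjective isometry $\phi$ of $\Ub$. Gao and Kechris proved that $\sim$ is a complete orbit equivalence relation \cite{GK}.

\subsection{A median cover}
A connected graph is \emph{median} if, for any three vertices, exactly one vertex lies on a geodesic between each two of them. These graphs are the $1$-skeleta of CAT(0) cube complexes, and we use the following standard facts \cite{BC,Che}. The \emph{hyperplanes} are the classes of the equivalence relation on edges generated by being opposite in a $4$-cycle. Deleting a hyperplane leaves two components, its \emph{half-spaces}. A geodesic crosses once each hyperplane that separates its ends, and crosses no other. Finite sets have finite convex hulls. A convex subgraph is median, and its hyperplanes are the nonempty traces of the ambient ones. The product of a median graph with an edge is median. If two median graphs are glued along a common nonempty convex subgraph, then the result is median, both pieces are convex in it, and every $4$-cycle lies in one piece.

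Fix a countable dense set $D\subseteq\Ub$. A \emph{labelled graph} is a nonempty median graph in which every hyperplane has a \emph{level} in $\Nb$ and every vertex $x$ has a \emph{label} $f(x)\in D$, subject to
\[ d(f(x),f(y))<4^{-j}\quad\text{whenever $x$ and $y$ are joined by an edge of level $j$.} \]
There are countably many finite labelled graphs up to isomorphism, and they can be glued along common convex subgraphs. Starting from one vertex and performing one gluing at a time, with the usual Fra\"{\i}ss\'e bookkeeping, we obtain a countable labelled graph $C$ with the following property.
\begin{itemize}
\item[(E)] If $A$ is a nonempty finite convex subgraph of $C$, and $A^+$ is a finite labelled graph containing $A$ as a convex labelled subgraph, then the inclusion of $A$ extends to an isomorphism of $A^+$ onto a convex labelled subgraph of $C$.
\end{itemize}
Attaching edges of level $0$ shows that $f(C)=D$.

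Let $H$ be the set of half-spaces of $C$. Write $\ell(h)$ for the level of $h\in H$ and $H_j$ for the set of half-spaces of level $j$. We identify a vertex with the set of half-spaces containing it. For $x,y\subseteq H$ and $c\in\{2,4\}$ put
\[ \rho_c(x,y)=\sum_{h\in x\sd y}c^{-\ell(h)}\in[0,\infty], \]
and let $C_c$ be the $\rho_c$-closure of $C$ in the power set of $H$. Then $\rho_4\le\rho_2$ and $C_2\subseteq C_4$. Following a geodesic shows that $d(f(x),f(y))\le\rho_4(x,y)$ on $C$. Hence $f$ extends to a map $f:C_4\to\Ub$ which is $1$-Lipschitz for $\rho_4$.

\begin{lemma}\label{L-lift}
For every surjective isometry $\phi$ of $\Ub$ there is a level-preserving permutation $\gamma$ of $H$ such that $\gamma(C_2)=C_2$ and $f\circ\gamma=\phi\circ f$ on $C_2$.
\end{lemma}

\begin{proof}
Call $\psi:A\to A'$ an \emph{$n$-map} if it is a level-preserving graph isomorphism between nonempty finite convex subgraphs of $C$ and $d(\phi f(x),f(\psi x))<4^{-n}$ for all $x\in A$. Any map between single vertices is a $0$-map. Say that a half-space \emph{cuts} $A$ if it contains some but not all vertices of $A$. An $n$-map induces a level-preserving bijection $\psi_*$ from the half-spaces cutting $A$ to those cutting $A'$. It is characterized by the condition that $h\in x$ if and only if $\psi_*h\in\psi x$, for $x\in A$.

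We claim that for every finite convex $A^+\supseteq A$ there is an $(n+1)$-map $\psi'$ with domain $A^+$ such that $\psi'_*$ extends $\psi_*$ and
\[ \rho_2(\psi'x,\psi x)=2^{1-n}\qquad(x\in A). \]
All the defining inequalities are strict. We can therefore choose $\tilde f:A^+\to D$ so close to $\phi\circ f$ that $(A^+,\tilde f)$ is a labelled graph, $d(\phi f(x),\tilde f(x))<4^{-n-1}$ on $A^+$, and $d(f(\psi x),\tilde f(x))<4^{-n}$ on $A$. Glue the prism $A\times\{0,1\}$ to $A^+$ along $A\times\{1\}$. Give the new hyperplane level $n$, label $A^+$ by $\tilde f$, and label $(x,0)$ by $f(\psi x)$. The result is a labelled graph in which $A\times\{0\}$ is a convex copy of $A'$. Embed it in $C$ over $A'$ by (E), and let $\psi'$ be the restriction of the embedding to $A^+$. For $x\in A$, the vertices $\psi x$ and $\psi'x$ differ only in the two half-spaces of the new hyperplane, and these do not cut $A'$. So if $h$ cuts $A$, then $\psi_*h$ and $\psi'_*h$ cut $\psi'(A)$ in the same way and hence are equal. This proves the claim.

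The inverse of an $n$-map is an $n$-map for $\phi^{-1}$, so the claim also allows us to enlarge the range. Starting from a $0$-map, we build $n$-maps $\psi_n:A_n\to A_n'$, enlarging the domain at odd $n$ and the range at even $n$. At each enlargement we include all earlier domains, respectively ranges. We also arrange that the $A_n$ with $n$ odd, and the $A_n'$ with $n$ even, exhaust $C$. Then $\gamma=\bigcup_n(\psi_n)_*$ is a level-preserving permutation of $H$.

Let $n$ be odd and $x\in A_n$, and put $x'=\psi_{n+1}^{-1}\psi_nx$. Then $\rho_2(x,x')=2^{1-n}$ and $\rho_2(\psi_{n+2}x',\psi_nx)=2^{-n}$. Since $\psi_{n+2}$ is isometric for $\rho_2$, we get $\rho_2(\psi_{n+2}x,\psi_nx)\le2^{2-n}$. Thus for each $x\in C$ the sequence $(\psi_nx)$, with $n$ large and odd, is $\rho_2$-Cauchy. Every half-space cuts $A_n$ for all large odd $n$, so this sequence converges to $\gamma x$ pointwise on $H$. By Fatou's lemma it converges in $\rho_2$. Hence $\gamma x\in C_2$ and $f(\gamma x)=\phi f(x)$. By symmetry $\gamma^{-1}x\in C_2$, and the lemma follows by continuity.
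\end{proof}

\subsection{Countable structures and a summability condition}
Put $P=C\times C\times\Qb\times\Qb\times\Nb$ and $I=P\times\{0,1\}$. For $p=(x,y,q,r,m)\in P$ set $x_{(p,0)}=x$ and $x_{(p,1)}=y$. Every vertex of $C$ is then $x_i$ for infinitely many $i\in I$. Given $Y\in F(\Ub)$, we say that $p$ has \emph{$Y$-type} $(q,r)$ if
\begin{equation}\label{E-type}
d(f(x),f(y))<q,\qquad d(f(x),Y)<r,\qquad d(f(y),Y)<r,
\end{equation}
and that it has $Y$-type $0$ otherwise.

For $j\in\Nb$ let $v_j=\{(i,h)\in I\times H_j:h\in x_i\}$. Let $\Sigma_j$ be the countable set of subsets of $I\times H_j$ which differ from $v_j$ by a finite set. With $o$ a new symbol, form the disjoint union
\[ V=\{o\}\sqcup I\sqcup H\sqcup(I\times H)\sqcup\bigsqcup_j\Sigma_j . \]
Let $\cS^Y$ be the structure on $V$ consisting of the following symmetric relations:
\begin{enumerate}
\item[(i)] the identity relation on each of the sets $V$, $\{o\}$, $I$, $H_j$, $I\times H$, $\Sigma_j$;
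\item[(ii)] the relation joining each $(i,h)$ to $i$ and to $h$;
\item[(iii)] the relation joining each $s\in\bigsqcup_j\Sigma_j$ to its elements;
\item[(iv)] for each $(q,r)\in\Qb^2$, the relation joining $(p,0)$ to $(p,1)$ whenever $p$ has $Y$-type $(q,r)$.
\end{enumerate}
Only the relations in (iv) depend on $Y$, and they do so in a Borel way.

A permutation $\pi$ of $V$ preserving (i)--(iii) fixes $o$. It is induced by a permutation of $I$ and a level-preserving permutation of $H$. Conversely, two such permutations induce a $\pi$ preserving (i)--(iii) provided that all the numbers $n_j=|\pi v_j\sd v_j|$ are finite. Counting row by row gives
\begin{equation}\label{E-rows}
\sum_jc^{-j}n_j=\sum_{i\in I}\rho_c(\pi x_i,x_{\pi i})\qquad(c=2,4).
\end{equation}

Take independent $\Zb/2$-valued random variables $\varepsilon_j$ $(j\in\Nb)$ and $\delta_{i,h}$ $(i\in I,\ h\in H)$. Each $\varepsilon_j$ is uniform, and $\delta_{i,h}=1$ with probability $2^{-\ell(h)-2}$. Set
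\[ \beta_s=\varepsilon_j+\sum_{(i,h)\in s\sd v_j}\delta_{i,h}\qquad(s\in\Sigma_j), \]
and set $\beta_v=0$ for all other $v\in V$. Let $\nu$ be the law of $(\beta_v)_{v\in V}$ on $B=(\Zb/2)^V$. From now on $\beta_v$ denotes the coordinate function on $B$.

Every $\pi$ preserving (i)--(iii) preserves $\nu$. Indeed, for $s\in\Sigma_j$,
\[ \beta_{\pi s}=\beta_{\pi v_j}+\sum_{(i,h)\in s\sd v_j}\delta_{\pi i,\pi h}, \]
and the variables $\beta_{\pi v_j}$ are uniform, independent of each other, and independent of the $\delta_{i,h}$. Moreover,
\begin{equation}\label{E-prob}
\nu(\beta_{\pi v_j}\neq\beta_{v_j})=\tfrac12\big(1-(1-2^{-j-1})^{n_j}\big).
\end{equation}

\begin{lemma}\label{L-coding}
For $Y,Y'\in F(\Ub)$ the following are equivalent:
\begin{enumerate}
\item $Y\sim Y'$;
\item there is an isomorphism $\pi:\cS^Y\to\cS^{Y'}$ with $\sum_j\nu(\beta_{\pi v_j}\neq\beta_{v_j})<\infty$;
\item there is an isomorphism $\pi:\cS^Y\to\cS^{Y'}$ with $\nu(\beta_{\pi v_j}\neq\beta_{v_j})\to0$.
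\end{enumerate}
\end{lemma}

\begin{proof}
(1)$\Rightarrow$(2). Let $Y'=\phi(Y)$, and take $\gamma$ from Lemma~\ref{L-lift}. Give $C_2$ the metric $\rho_2$. The pairs $(x,y)$ which underlie elements of $Y$-type $(q,r)$ are dense in the open subset of $C_2\times C_2$ defined by \eqref{E-type}. The map $\gamma\times\gamma$ carries this open set onto the corresponding set for $Y'$. The pairs which underlie elements of type $0$ make up all of $C\times C$, since we may take $q=0$. Within a type, every pair that occurs does so infinitely often.

Fix a type and an $\epsilon>0$. We match the elements having this $Y$-type with those having this $Y'$-type by going back and forth, as in the Weyl--von Neumann theorem. At step $n$ we take the first unmatched element on one side, alternating sides. We match it with an unmatched element on the other side so that the underlying pairs $(x,y)$ and $(x',y')$ satisfy $\rho_2(\gamma x,x')+\rho_2(\gamma y,y')<2^{-n}\epsilon$.

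Choosing the $\epsilon$ to be summable over the types, we obtain a permutation $\chi$ of $P$ which carries $Y$-types to $Y'$-types. Define $\pi(p,b)=(\chi p,b)$ on $I$ and $\pi=\gamma$ on $H$. Then $\sum_i\rho_2(\pi x_i,x_{\pi i})<\infty$, so $\sum_j2^{-j}n_j<\infty$ by \eqref{E-rows}. Thus $\pi$ extends to an isomorphism $\cS^Y\to\cS^{Y'}$, and \eqref{E-prob} is at most $2^{-j}n_j$.

(2)$\Rightarrow$(3). This is immediate.

(3)$\Rightarrow$(1). Since $(1-2^{-j-1})^{n_j}\le\exp(-2^{-j-1}n_j)$, we get $2^{-j}n_j\to0$ from \eqref{E-prob}. By \eqref{E-rows},
\begin{equation}\label{E-weak}
\sum_{i\in I}\rho_4(\pi x_i,x_{\pi i})<\infty .
\end{equation}
Each $x\in C$ equals $x_i$ for infinitely many $i$, so $\pi x\in C_4$. Likewise $\pi^{-1}x\in C_4$. Hence $\pi$ acts as a surjective isometry of $C_4$.

Suppose that $x,y\in C$ and $q,r\in\Qb$ satisfy \eqref{E-type}. For each $p=(x,y,q,r,m)$, the isomorphism $\pi$ maps $\{(p,0),(p,1)\}$ onto $\{(p',0),(p',1)\}$ for some $p'$ of $Y'$-type $(q,r)$. Letting $m\to\infty$ and using \eqref{E-weak}, we get $d(f(\pi x),f(\pi y))\le q$ and $d(f(\pi x),Y')\le r$. Taking first $r=2$ and then $y=x$, we conclude that
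\[ d(f(\pi x),f(\pi y))\le d(f(x),f(y)),\qquad d(f(\pi x),Y')\le d(f(x),Y). \]
As $f(C)$ is dense, there is a $1$-Lipschitz map $\phi:\Ub\to\Ub$ with $\phi(Y)\subseteq Y'$ and $\phi\circ f=f\circ\pi$ on $C$. By continuity the last identity holds on $C_4$.

Condition \eqref{E-weak} also holds for $\pi^{-1}$. So there is a $1$-Lipschitz map $\phi'$ with $\phi'(Y')\subseteq Y$ and $\phi'\circ f=f\circ\pi^{-1}$ on $C_4$. The maps $\phi$ and $\phi'$ are mutually inverse, and therefore $Y\sim Y'$.
\end{proof}

\section{Twisted Poisson actions}\label{S-Poisson}

In this section and the next, $G$ is a noncompact second countable locally compact group with a left Haar measure. Fix an increasing sequence of compact symmetric neighbourhoods $K_n$ of $e$ such that every compact set lies in one of them. By noncompactness we can recursively choose $g_j\in G$ so that the compact symmetric sets
\[ T_j=K_j\{g_j,g_j^{-1}\}K_j \]
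are pairwise disjoint and do not contain $e$.

\subsection{The recolouring relation}
Let $Z=(V\sqcup B)\times[0,1)$, with counting measure on $V$, the measure $\nu$ on $B$, and Lebesgue measure on $[0,1)$. A point of $Z$ is said to \emph{lie over} its first coordinate. We treat subsets of $V\sqcup B$, and functions on it, as subsets of $Z$ and functions on $Z$.

Let $\Omega=G\times Z$, with the product measure $m$ and with $G$ acting by left translation. For $p\in\Omega$ write $z_p\in Z$ for its \emph{mark} and $t_p\in[0,1)$ for its last coordinate. Choose finite sets $V_n$ increasing to $V$, and put
\[ \Omega_n=K_n\times(V_n\sqcup B)\times[0,1),\qquad\Lambda_n=\Omega_n\times\{0,\dots,n\}. \]

Let $X$ be the space of subsets of $\Omega\times\Nb$ which meet every $\Lambda_n$ in a finite set and whose elements have distinct $t$-coordinates. Let $\mu$ be the law on $X$ of the Poisson process whose intensity is $m$ times counting measure. We refer to \cite{LP} for Poisson processes. We view $x\in X$ as a countable subset of $\Omega$ coloured by natural numbers, and we write $x^\circ\subseteq\Omega$ for its set of points of colour $0$.

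Put $(x,y)\in\cR$ if $y$ arises from $x$ by changing the colours of finitely many points. Put $(x,y)\in\cR_n$ if moreover $x$ and $y$ agree outside $\Lambda_n$. We give $\cR$ the usual measure, obtained by integrating counting measure over $(X,\mu)$. The group $G$ acts on $X$ and on $\cR$ preserving the measures.

\begin{lemma}\label{L-relation}
The equivalence relation $\cR$ is measure preserving, hyperfinite, and ergodic. The representation of $G$ on the orthogonal complement in $L^2(\cR)$ of the indicator of the diagonal is equivalent to $\lambda_G^{\oplus\Nb}$.
\end{lemma}

\begin{proof}
Given everything except the colours of the points in $\Lambda_n$, these colours are independent and uniform on $\{0,\dots,n\}$. So the finite equivalence relations $\cR_n$ preserve $\mu$, and they increase to $\cR$.

Let $\varphi$ be a bounded function of mean zero depending only on $x\cap\Lambda_n$, and let $N\ge n$. The squared norm of the projection of $\varphi$ onto the $\cR_N$-invariant functions is the expectation of $\varphi(x)\overline{\varphi(y)}$, where $y$ is uniform in the $\cR_N$-class of $x$. Record each point of $\Omega_n$ of colour at most $N$ together with its colours in $x$ and in $y$. This gives a Poisson process on $\Omega_n\times\{0,\dots,N\}^2$. The variables $\varphi(x)$ and $\varphi(y)$ depend on two regions whose intersection has intensity $(n+1)^2m(\Omega_n)/(N+1)$. Erasing the points in this intersection makes the two variables independent, and it changes them with probability tending to $0$ as $N\to\infty$. So the expectation tends to $0$. Such $\varphi$ are dense among the functions of mean zero, which proves ergodicity.

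Off the diagonal, the $G$-coordinate of the recoloured point with least $t_p$ is an equivariant Borel map to $G$. By Mackey's imprimitivity theorem, this part of $L^2(\cR)$ is a multiple of $\lambda_G$. On the diagonal, $L^2(X)\ominus\Cb$ is the sum of the symmetric powers of positive degree of $L^2(\Omega\times\Nb)\cong\lambda_G^{\oplus\Nb}$. This sum contains $\lambda_G^{\oplus\Nb}$, and by Fell's absorption principle it is contained in $\lambda_G^{\oplus\Nb}$. The last assertion follows.
\end{proof}

In particular, the von Neumann algebra $L(\cR)$ is isomorphic to $R$.

\subsection{Kernels and signs}
For $\xi=(x,y)\in\cR$ we call the finite set $\ch(\xi)=x^\circ\sd y^\circ$ the \emph{charge} of $\xi$. It satisfies $\ch(x,y)\sd\ch(y,z)=\ch(x,z)$. For a function $\omega:\Omega\times\Omega\to\Zb/2$ and sets $F,F'\subseteq\Omega$, write
\[ \omega(F,F')=\sum_{p\in F,\ p'\in F'}\omega(p,p') \]
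whenever only finitely many terms are nonzero. This expression is additive in each variable for symmetric difference.

A \emph{kernel} is a symmetric Borel function $k:\Omega\times\Omega\to\Zb/2$. Put $k^<(p,p')=k(p,p')$ if $t_p<t_{p'}$, and $k^<(p,p')=0$ otherwise. By biadditivity,
\[ \sigma_k(x,y,z)=(-1)^{k^<(\ch(x,y),\,\ch(y,z))} \]
is a $2$-cocycle on $\cR$. Let $M_k$ be the associated Feldman--Moore algebra \cite{FM}. We regard its elements as functions in $L^2(\cR)=L^2(M_k)$, with trace and product
\[ \tau(a)=\int_Xa(x,x)\,d\mu(x),\qquad(ab)(x,z)=\sum_ya(x,y)b(y,z)\sigma_k(x,y,z). \]
If $k$ is $G$-invariant, then $\alpha_g(a)(x,y)=a(g^{-1}x,g^{-1}y)$ defines a continuous action of $G$ on $M_k$.

\begin{lemma}\label{L-JW}
Let $k$ be a kernel. Let $\omega:\Omega\times\Omega\to\Zb/2$ be a Borel function vanishing on the diagonal such that
\begin{enumerate}
\item $\omega(p,p')+\omega(p',p)=k(p,p')$ whenever $t_p\neq t_{p'}$, and
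\item for almost every $p$, the function $\omega(p,\cdot)$ is supported on a set of finite measure.
\end{enumerate}
Put
\[ q(F)=\sum_{p,p'\in F,\ t_{p'}<t_p}\omega(p,p'),\qquad\eta(x,y)=(-1)^{q(\ch(x,y))+\omega(\ch(x,y),\,y^\circ)} . \]
Then for every kernel $k'$, multiplication by $\eta$ is an isomorphism $M_{k'}\to M_{k'+k}$. It is equivariant if $k$, $k'$, and $\omega$ are $G$-invariant.
\end{lemma}

\begin{proof}
By (2) and the Mecke formula, almost every $x$ has the property that each of its points $p$ satisfies $\omega(p,p')=1$ for only finitely many $p'\in x^\circ$. Recolouring finitely many points does not affect this property, so $\eta$ is defined almost everywhere.

Let $x,y,z$ be equivalent, and put $F=\ch(x,y)$ and $F'=\ch(y,z)$. On the points of $x$, the function $k^<+\omega$ is symmetric by (1) and zero on the diagonal. The value $q(F)$ is the sum of this function over the two-element subsets of $F$. Hence
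\[ q(F)+q(F')+q(F\sd F')=k^<(F,F')+\omega(F,F'). \]
Also,
\[ \omega(F,y^\circ)+\omega(F',z^\circ)+\omega(F\sd F',z^\circ)=\omega(F,y^\circ\sd z^\circ)=\omega(F,F'). \]
Adding these gives $\eta(x,y)\eta(y,z)\eta(x,z)=\sigma_k(x,y,z)$. Since $\sigma_{k'+k}=\sigma_{k'}\sigma_k$, the unitary operator of multiplication by $\eta$ intertwines the two products. If $\omega$ is invariant, then so is $\eta$.
\end{proof}

Let $n(p)$ be the least $n$ with $p\in\Omega_n$. Write $p'\prec p$ if $(n(p'),t_{p'})$ strictly precedes $(n(p),t_p)$ lexicographically. For any kernel $k$, Lemma~\ref{L-JW} applies to the function $\omega(p,p')$ which equals $k(p,p')$ for $p'\prec p$ and is zero otherwise. We denote the resulting sign function by $\eta_k$. It identifies $M_k$ with $M_0=L(\cR)\cong R$.

For a Borel set $A\subseteq Z$, let $\theta_A$ be the unitary operator on $L^2(\cR)$ of multiplication by
\[ \xi\mapsto(-1)^{|\{p\in\ch(\xi)\,:\,z_p\in A\}|}. \]
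This function is a $1$-cocycle, so $\theta_A$ restricts to an automorphism of every $M_k$.

Let $M_k^{(n)}$ be the set of elements of $M_k$ which are supported on $\cR_n$ and there depend only on $x\cap\Lambda_n$ and $y\cap\Lambda_n$. These sets form an increasing sequence of von Neumann subalgebras, each invariant under all the $\theta_A$. Their union is $\|\cdot\|_2$-dense. Indeed, by martingale convergence, a function supported on $\cR_n\cap\{|x\cap\Lambda_n|\le r\}$ is approximated by bounded functions with the same support condition which depend only on the restrictions to some $\Lambda_N$.

\begin{lemma}\label{L-free}
For every $G$-invariant kernel $k$, the action $\alpha$ on $M_k$ is free and $\kappa_{\alpha,0}\cong\lambda_G^{\oplus\Nb}$.
\end{lemma}

\begin{proof}
The second assertion is Lemma~\ref{L-relation}. Let $s\neq e$, and choose $E\subseteq\Omega$ with $0<m(E)<\infty$ and $sE\cap E=\emptyset$. Define unitaries in $L^\infty(X)\subseteq M_k$ by $u_n(x)=(-1)^{|x\cap(E\times\{n\})|}$. Then $u_n$ commutes with $M_k^{(l)}$ for $n>l$, so $(u_n)$ is a central sequence. On the other hand, $\tau(\alpha_s(u_n)u_n)=\exp(-4m(E))<1$ for all $n$. Hence $\alpha_s$ is not inner.
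\end{proof}

\subsection{Asymptotic commutation}
Let $k_j:Z\times Z\to\Zb/2$, for $j\in\Nb$, be symmetric Borel functions. They determine a $G$-invariant kernel by
\begin{equation}\label{E-kernel}
k\big((s,z),(s',z')\big)=\begin{cases}k_j(z,z')&\text{if }s^{-1}s'\in T_j,\\0&\text{if }s^{-1}s'\notin\bigcup_jT_j.\end{cases}
\end{equation}
We apply $k_j$ to points of $\Omega$ through their marks. For $c\in M_k$, let $\Theta_j^c$ be the operator on $L^2(\cR)$ of multiplication by
\[ \xi\mapsto\int_\cR(-1)^{k_j(\ch(\xi),\,\ch(\zeta))}\,|c(\zeta)|^2\,d\zeta . \]
For a unitary $w\in M_k$ we regard $\Ad w$ as a unitary operator on $L^2(\cR)$.

\begin{lemma}\label{L-asymptotic}
Let $c\in M_k$ be unitary. Then $\Ad\alpha_{g_j}(c)-\Theta_j^c\to0$ in the weak operator topology. If for all $j$ in an infinite set $J$ we have $\Theta_j^c=\theta_{A_j}$ for some Borel sets $A_j\subseteq Z$, then the convergence is strong along $J$.
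\end{lemma}

\begin{proof}
We show that for arbitrary $a,b,c\in M_k$,
\begin{equation}\label{E-limit}
\sup_{A\subseteq Z}\big|\big\langle\alpha_{g_j}(c)\,a\,\alpha_{g_j}(c)^*-\Theta_j^ca,\ \theta_Ab\big\rangle\big|\longrightarrow0,
\end{equation}
where $A$ ranges over Borel sets. On bounded sets, the inner product is $\|\cdot\|_2$-continuous in $a,b,c$, uniformly in $j$ and $A$. By Kaplansky's density theorem it is enough to show that it vanishes when $a,b,c\in M_k^{(n)}$ and $j\ge n$. As $M_k^{(n)}$ is $\theta_A$-invariant, we may take $A=\emptyset$.

Write $g=g_j$. The sets $\Omega_n$ and $g\Omega_n$ are disjoint, and $k(p,p')=k_j(z_p,z_{p'})$ for $p\in\Omega_n$ and $p'\in g\Omega_n$. The products $\alpha_g(c)a$ and $b\alpha_g(c)$ are supported on those pairs in $\cR$ which consist of a recolouring $\xi$ inside $\Lambda_n$ and a recolouring $g\zeta$ inside $g\Lambda_n$. At such a pair their values are, respectively,
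\[ a(\xi)c(\zeta)(-1)^{k^<(g\ch(\zeta),\,\ch(\xi))}\quad\text{and}\quad b(\xi)c(\zeta)(-1)^{k^<(\ch(\xi),\,g\ch(\zeta))}. \]
The $t$-coordinates are distinct, so the product of the two signs is $(-1)^{k_j(\ch(\xi),\ch(\zeta))}$. The restrictions of the Poisson process to $\Lambda_n$ and $g\Lambda_n$ are independent. Therefore
\[ \langle\alpha_g(c)a\alpha_g(c)^*,b\rangle=\langle\alpha_g(c)a,\ b\alpha_g(c)\rangle=\langle\Theta_j^ca,b\rangle, \]
and \eqref{E-limit} follows.

Taking $A=\emptyset$ in \eqref{E-limit} gives the weak convergence. If $\Theta^c_j=\theta_{A_j}$, then taking $A=A_j$ and $b=a$ gives
\[ \langle\Ad\alpha_{g_j}(c)(a),\theta_{A_j}a\rangle\to\|a\|_2^2 . \]
Both vectors have norm $\|a\|_2$, so their difference tends to $0$.
\end{proof}

\section{Completeness of conjugacy}\label{S-complete}

For $Y\in F(\Ub)$ consider the following countably many symmetric functions on $Z\times Z$. Each is zero wherever it is not specified by the formula or by symmetry.
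\begin{enumerate}
\item[(a)] The function $1_A(z)1_A(z')$, for each set $A=V\times J$ or $A=B\times J$ with $J\subseteq[0,1)$ a half-open dyadic interval.
\item[(b)] The indicator of each relation of $\cS^Y$.
\item[(c)] The function $(v,b)\mapsto\beta_v(b)$ on $V\times B$.
\item[(d)] For each $n\in\Nb$, the function $(o,b)\mapsto\beta_{v_n}(b)$ on $\{o\}\times B$.
\end{enumerate}
Arrange them in a sequence $(k_j^Y)$ according to a scheme which does not depend on $Y$. Each entry of (a), (b), and (c) is to occur infinitely often. The $n$th entry of (d) is to occur exactly once, at an index $j(n)$. Let $k^Y$ be the kernel given by \eqref{E-kernel}, and let $\alpha^Y$ be the action of $G$ on $M^Y=M_{k^Y}$.

\begin{lemma}\label{L-forward}
If $Y\sim Y'$, then $\alpha^Y$ and $\alpha^{Y'}$ are conjugate.
\end{lemma}

\begin{proof}
Take $\pi$ as in Lemma~\ref{L-coding}(2), and let it act on $B$ by $\beta_{\pi v}(\pi b)=\beta_v(b)$. This action preserves $\nu$. So $\pi$ acts on $Z$, $\Omega$, $X$, and $\cR$, preserving the measures, the colours, and the $t$-coordinates, and commuting with $G$. It therefore conjugates $\alpha^Y$ to the action associated with the functions $\tilde k_j$ defined by $\tilde k_j(\pi z,\pi z')=k_j^Y(z,z')$. Let $\tilde k$ be the corresponding kernel.

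For the entries of types (a), (b), and (c) we have $\tilde k_j=k_j^{Y'}$. For those of type (d) we have $\tilde k_{j(n)}(o,b)=\beta_{\pi v_n}(b)$. Hence the kernel $k=\tilde k+k^{Y'}$ is supported on pairs with one mark over $o$ and the other over $B$.

Put $\omega(p,p')=k(p,p')$ if $z_p$ lies over $B$, and $\omega(p,p')=0$ otherwise. For $p=(s,b,t)$, the support of $\omega(p,\cdot)$ is the union of the sets $sT_{j(n)}\times\{o\}\times[0,1)$ over those $n$ with $\beta_{\pi v_n}(b)\neq\beta_{v_n}(b)$. By the Borel--Cantelli lemma there are only finitely many such $n$ for almost every $b$. The support then has finite measure. Since $\omega$ is $G$-invariant, Lemma~\ref{L-JW} gives an equivariant isomorphism $M_{\tilde k}\to M^{Y'}$.
\end{proof}

\begin{lemma}\label{L-backward}
If $\alpha^Y$ and $\alpha^{Y'}$ are conjugate, then $Y\sim Y'$.
\end{lemma}

\begin{proof}
Let $\Phi:M^Y\to M^{Y'}$ be a conjugacy, regarded also as a unitary operator on $L^2(\cR)$. Write $\Theta_j$ and $\Theta_j'$ for the operators of Lemma~\ref{L-asymptotic} attached to $Y$ and $Y'$. For every unitary $c\in M^Y$,
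\begin{equation}\label{E-Ad}
\Phi\circ\Ad\alpha^Y_{g_j}(c)\circ\Phi^{-1}=\Ad\alpha^{Y'}_{g_j}(\Phi c).
\end{equation}
Along the indices which carry one fixed entry of type (a), (b), or (c), the operators $\Theta_j^c$ and $\Theta_j'^{\,\Phi c}$ do not depend on $j$. Lemma~\ref{L-asymptotic} therefore gives
\begin{equation}\label{E-exact}
\Phi\,\Theta_j^c\,\Phi^{-1}=\Theta_j'^{\,\Phi c}\qquad\text{for all $j$ of type (a), (b), or (c).}
\end{equation}

We will use two observations. First, if a unitary operator is a countable convex combination of unitary operators, then it equals each one that occurs with positive weight. This follows from strict convexity of the Hilbert space norm.

Second, for every $A\subseteq Z$ of positive measure there is a unitary in $M^Y$ supported on pairs whose charge is a single point with mark in $A$. To see this, note that almost every $x$ has points in $G\times A$ of colour $0$ or $1$, and that one of them is first for $\prec$. Switching the colour of this point between $0$ and $1$ defines an involution in the full group of $\cR$. The indicator of its graph is the required unitary. We call it a \emph{test unitary} for $A$.

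\emph{Step 1.} Let $k_j^Y=k_j^{Y'}$ be the function of type (a) attached to a set $A$. For any unitary $c$, the operators $\Theta_j^c$ and $\Theta_j'^{\,\Phi c}$ are convex combinations of $\id$ and $\theta_A$. If $c$ is a test unitary for $A$, then $\Theta_j^c=\theta_A\neq\id$. So \eqref{E-exact} and the first observation give $\Phi\theta_A\Phi^{-1}=\theta_A$.

Fix $\xi\in\cR$. For all large $l$, the number of points of $\ch(\xi)$ lying over $V$ equals the number of dyadic intervals $J$ of length $2^{-l}$ for which the sign defining $\theta_{V\times J}$ is $-1$ at $\xi$. The same holds for $B$. Hence $\Phi$ commutes with multiplication by every bounded function of these two numbers of points. In particular, $\Phi$ preserves the space of functions supported on pairs whose charge is a single point lying over $V$.

\emph{Step 2.} For $v\in V$ let $c_v$ be a test unitary for $\{v\}$. By Step 1 we can write $\Phi c_v=\sum_{w\in V}c_{v,w}$ in $L^2(\cR)$, where $c_{v,w}$ is supported on pairs whose charge is a single point over $w$. Apply \eqref{E-exact} to the identity relation on $V$. This gives
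\[ \Phi\theta_{\{v\}}\Phi^{-1}=\sum_{w\in V}\|c_{v,w}\|_2^2\,\theta_{\{w\}} . \]
The operators $\theta_{\{w\}}$ are distinct, so exactly one $c_{v,w}$ is nonzero. Call its index $\pi v$. Then $\Phi\theta_{\{v\}}\Phi^{-1}=\theta_{\{\pi v\}}$. The same argument for $\Phi^{-1}$ shows that $\pi$ is a permutation of $V$.

\emph{Step 3.} Let $E$ be a relation of $\cS^Y$ and $E'$ the corresponding relation of $\cS^{Y'}$. Write $E(v)$ for the set of elements related to $v$. Applying \eqref{E-exact} to $c_v$ gives
\[ \Phi\theta_{E(v)}\Phi^{-1}=\theta_{E'(\pi v)} . \]
Evaluating both sides at $\Phi c_w$ shows that $w\in E(v)$ if and only if $\pi w\in E'(\pi v)$. Thus $\pi$ is an isomorphism $\cS^Y\to\cS^{Y'}$, and in particular $\pi o=o$.

Put $B_v=\{b\in B:\beta_v(b)=1\}$. Applying \eqref{E-exact} to $c_v$ and the function of type (c) gives
\begin{equation}\label{E-beta}
\Phi\theta_{B_v}\Phi^{-1}=\theta_{B_{\pi v}}\qquad(v\in V).
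\end{equation}

\emph{Step 4.} Both $c_o$ and $\Phi c_o$ are supported on pairs whose charge is a single point over $o$. Hence
\[ \Theta_{j(n)}^{c_o}=\Theta_{j(n)}'^{\,\Phi c_o}=\theta_{B_{v_n}} . \]
Apply the strong convergence in Lemma~\ref{L-asymptotic} to both sides of \eqref{E-Ad}. Together with \eqref{E-beta}, it gives
\[ \theta_{B_{\pi v_n}}-\theta_{B_{v_n}}=\Phi\theta_{B_{v_n}}\Phi^{-1}-\theta_{B_{v_n}}\longrightarrow0\quad\text{strongly.} \]

Let $W\subseteq\cR$ be the set of pairs $(x,y)$ such that $y$ arises from $x$ by changing the colour of one point of $K_0\times B\times[0,1)$ from $0$ to $1$. For a Borel set $A\subseteq B$, the part of $W$ where this point lies over $A$ has measure $|K_0|\nu(A)$, where $|K_0|>0$ is the Haar measure of $K_0$. Therefore
\[ 4|K_0|\,\nu(\beta_{\pi v_n}\neq\beta_{v_n})=\big\|(\theta_{B_{\pi v_n}}-\theta_{B_{v_n}})1_W\big\|_2^2\longrightarrow0 . \]
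So $\pi$ satisfies Lemma~\ref{L-coding}(3), and $Y\sim Y'$.
\end{proof}

\begin{theorem}\label{T-complete}
Let $G$ be a noncompact second countable locally compact group. There is a Borel map $Y\mapsto\alpha^Y$ from $F(\Ub)$ to $\Act(G,R)$ such that
\begin{enumerate}
\item $\alpha^Y$ is conjugate to $\alpha^{Y'}$ if and only if $Y\sim Y'$;
\item every $\alpha^Y$ is free and satisfies $\kappa_{\alpha^Y,0}\cong\lambda_G^{\oplus\Nb}$;
\item the $\alpha^Y$ preserve a common Cartan subalgebra of $R$ and agree on it.
\end{enumerate}
Consequently, conjugacy is a complete orbit equivalence relation on $\Act(G,R)$, and on every invariant Borel subset containing the free actions with $\kappa_{\alpha,0}\cong\lambda_G^{\oplus\Nb}$.
\end{theorem}

\begin{proof}
Identify $M^Y$ with $L(\cR)=R$ by multiplication by $\eta^Y=\eta_{k^Y}$. Then $\alpha_g^Y$ acts on $L^2(\cR)$ as $\eta^YU_g\eta^Y$, where $U_g$ is translation by $g$. The defining formula shows that $\eta^Y(x,y)$ is jointly Borel in $Y$ and $(x,y)$. Hence $Y\mapsto\tau(\alpha_g^Y(a)b)$ is Borel for all $g\in G$ and $a,b\in R$. Countably many of the continuous functions $\alpha\mapsto\tau(\alpha_g(a)b)$ separate the points of $\Act(G,R)$, so these functions generate its Borel structure. Thus $Y\mapsto\alpha^Y$ is Borel.

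Assertion (1) is Lemmas~\ref{L-forward} and \ref{L-backward}, and (2) is Lemma~\ref{L-free}. Since $\eta^Y=1$ on the diagonal, every $\alpha^Y$ restricts to the Poisson action on $L^\infty(X)$. This gives (3). Finally, $\sim$ is complete, and conjugacy is itself the orbit equivalence relation of a Polish group action.
\end{proof}

For noncompact $G$, an action with $\kappa_{\alpha,0}\cong\lambda_G^{\oplus\Nb}$ is mixing. A compact group has no weakly mixing action on $R$. So the following corollary covers every group for which the problem of \cite[Thms.\ 4.4 and 4.5]{KLP} arises on $R$.

\begin{corollary}
Let $G$ be a noncompact second countable locally compact group. Consider the weakly mixing actions on $R$ whose Koopman representation is weakly contained in $\lambda_G$. Conjugacy of these actions is a complete orbit equivalence relation. In particular, it is a complete analytic set, isomorphism of countable graphs is Borel reducible to it, and it is not classifiable by countable structures. The same holds for automorphisms of $R$ with countable Lebesgue spectrum.
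\end{corollary}

\begin{corollary}
Let $G$ be as above, and let $M$ be a McDuff II$_1$ factor with separable predual. Then conjugacy of $G$-actions on $M$ is a complete orbit equivalence relation.
\end{corollary}

\begin{proof}
Write $M\cong M\vt R$ and use the actions $\id_M\otimes\alpha^Y$. By ergodicity of $\alpha^Y$, the fixed point algebra is $M\otimes1$, and its relative commutant is $1\otimes R$. So a conjugacy between two of these actions restricts to a conjugacy between the corresponding $\alpha^Y$.
\end{proof}

\begin{remark}
If $G$ is countable and amenable, then all the $\alpha^Y$ are cocycle conjugate by Ocneanu's theorem \cite{Oc}. If $G=\Rb$, then the flows $\alpha^Y$ are outer and ergodic with full spectrum, so they have full Connes spectrum. They are then cocycle conjugate by \cite{HM}. In both cases conjugacy attains the maximal complexity inside a single cocycle conjugacy class.
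\end{remark}

\section{Generic turbulence}\label{S-turb}

Write $\WM(G,R)$ for the set of weakly mixing actions. By \cite[Thm.\ 5.11]{KLP}, the action of $\Aut(R)$ on $\Act(G,R)$ is generically turbulent if and only if all its orbits are meager. When $G$ does not have property T, the same theorem shows that this is equivalent to generic turbulence on $\WM(G,R)$. We prove meagerness by showing that, along a suitable sequence in $G$, a generic action has both a subsequence with asymptotic commutation and a subsequence without it. The Gaussian perturbation below follows Connes and Weiss \cite{CW} and Kerr and Pichot \cite{KP}.

\begin{lemma}\label{L-transfer}
Let $\alpha\in\Act(G,R)$. Let $\gamma$ be a continuous trace-preserving action on an injective tracial von Neumann algebra $Q$ with separable predual, and let $\iota:R\to Q$ be a unital trace-preserving embedding. Let $K\subseteq G$ be compact, let $\cF$ be a finite subset of the unit ball of $R$, and let $\epsilon>0$. Then there is an $\alpha'\in\Act(G,R)$ such that, for all $a,b\in\cF$, $s\in K$, and $g\in G$,
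\begin{gather*}
\|\alpha_s'(a)-\alpha_s(a)\|_2\le\|\gamma_s(\iota a)-\iota\alpha_s(a)\|_2+2\epsilon,\\
\big|\,\|[\alpha_g'(a),b]\|_2-\|[\gamma_g(\iota a),\iota b]\|_2\,\big|\le4\epsilon .
\end{gather*}
\end{lemma}

\begin{proof}
The crossed product of $Q^{\vt\Zb}$ by the shift is an injective II$_1$ factor, and so is isomorphic to $R$ \cite{Con76}. Let $G$ act on it diagonally, fixing the unitary that implements the shift. We obtain an action $\alpha'$ on $R$ and an equivariant trace-preserving embedding $\varphi:Q\to R$.

The set $\cF\cup\alpha_K(\cF)$ is $\|\cdot\|_2$-compact, so it lies within $\epsilon/2$ of a finite-dimensional subfactor of $R$. After conjugating $\alpha'$ and $\varphi$ by a unitary, we may assume that $\varphi\circ\iota$ is the identity on this subfactor. Then $\|\varphi\iota(a)-a\|_2\le\epsilon$ on $\cF\cup\alpha_K(\cF)$. Both inequalities follow from the triangle inequality.
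\end{proof}

\begin{lemma}\label{L-generic}
Suppose that $G$ does not have property T, and fix a unitary $u\in R$ of trace zero. There is a sequence $(h_n)$ in $G$ such that, for every infinite set $N\subseteq\Nb$, each of the following conditions holds for a comeager set of $\alpha\in\Act(G,R)$:
\begin{enumerate}
\item there is an infinite subset of $N$ along which $\|[\alpha_{h_n}(a),b]\|_2\to0$ for all $a,b\in R$;
\item $\|[\alpha_{h_n}(u),u]\|_2>1/2$ for infinitely many $n\in N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Delorme--Guichardet theorem there is an unbounded continuous function $\psi:G\to[0,\infty)$ which is conditionally of negative type \cite{BHV}. Choose $h_n$ with $\psi(h_n)\to\infty$.

For $l\ge1$ and a finite subset $\cF$ of the unit ball of $R$, consider the open sets
\begin{align*}
U_{\cF,l}&=\bigcup_{n\in N,\ n\ge l}\Big\{\alpha:\max_{a,b\in\cF}\|[\alpha_{h_n}(a),b]\|_2<1/l\Big\},\\
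U_l'&=\bigcup_{n\in N,\ n\ge l}\big\{\alpha:\|[\alpha_{h_n}(u),u]\|_2>1/2\big\}.
\end{align*}
It is enough to prove that they are dense. For (1), one then lets $\cF$ increase through a countable $\|\cdot\|_2$-dense subset of the unit ball.

Fix $\alpha\in\Act(G,R)$ and an integer $r\ge2$. For $t>0$ the function $e^{-t\psi}$ is positive definite. So there is a continuous Gaussian action of $G$ on a probability space $(X',\mu')$ with a standard Gaussian variable whose correlation with its $g$-translate is $e^{-t\psi(g)}$ \cite[App.\ A.7]{BHV}. Use the quantiles of this variable to divide $X'$ into sets $X_1,\dots,X_r$ of equal measure. The number $\mu'(gX_i\cap X_j)$ is a continuous function of the correlation. Therefore $\sum_{i\neq j}\mu'(sX_i\cap X_j)\to0$ as $t\to0$, uniformly for $s$ in compact sets. For fixed $t$, we have $\mu'(h_nX_i\cap X_j)\to r^{-2}$.

Suppose that $\iota_1,\dots,\iota_r$ are equivariant unital embeddings of $(R,\alpha)$ into a hyperfinite II$_1$ factor $S$ with a continuous $G$-action. Let $\gamma$ be the diagonal action on $Q=L^\infty(X')\vt S$, and put
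\[ \iota(a)=\sum_{i=1}^r1_{X_i}\otimes\iota_i(a). \]
For $a,b$ in the unit ball of $R$,
\begin{gather}
\|\gamma_s(\iota a)-\iota\alpha_s(a)\|_2^2\le4\sum_{i\neq j}\mu'(sX_i\cap X_j),\label{E-close}\\
\|[\gamma_g(\iota a),\iota b]\|_2^2=\sum_{i,j}\mu'(gX_i\cap X_j)\,\|[\iota_i\alpha_g(a),\iota_j(b)]\|_2^2 .\label{E-comm}
\end{gather}
Take $t$ and $\epsilon$ small. By \eqref{E-close}, Lemma~\ref{L-transfer} produces an action $\alpha'$ in any prescribed neighbourhood of $\alpha$. Its commutator norms on any prescribed finite subset of the unit ball are within $4\epsilon$ of those computed by \eqref{E-comm}. It remains to choose $S$.

For $U_{\cF,l}$, take $S=R^{\vt r}$ with its $r$ coordinate embeddings. The terms of \eqref{E-comm} with $i\neq j$ vanish, so the upper limit of \eqref{E-comm} along $(h_n)$ is at most $4/r$. Thus $\alpha'\in U_{\cF,l}$ if $r$ is large and $\epsilon$ is small.

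For $U_l'$, take $r=2$ and $S=(R\vt R)\vt(R\vt R)\otimes M_2$, with the action $\alpha^{\otimes4}\otimes\id$. Let $w_1,w_2\in M_2$ be anticommuting self-adjoint unitaries. Write $a^\pm=\frac12(a\otimes1\pm1\otimes a)$, and put
\[ \iota_1(a)=a^+\otimes1\otimes1+a^-\otimes1\otimes w_1,\qquad\iota_2(a)=1\otimes a^+\otimes1+1\otimes a^-\otimes w_2 . \]
Under each spectral projection of $w_i$, the map $\iota_i$ places $a$ in a single tensor factor. So $\iota_1$ and $\iota_2$ are equivariant unital embeddings. We have
\[ [\iota_1(a),\iota_2(b)]=2\,a^-\otimes b^-\otimes w_1w_2, \]
which has $2$-norm $1$ when $a$ and $b$ are unitaries of trace zero. For $a=b=u$, the lower limit of \eqref{E-comm} along $(h_n)$ is therefore at least $1/2$. Since $1/\sqrt2>1/2$, we get $\alpha'\in U_l'$ for small $\epsilon$.
\end{proof}

\begin{theorem}\label{T-turb}
Let $G$ be a second countable locally compact group without property T. Then every conjugacy class in $\Act(G,R)$ is meager, and the actions of $\Aut(R)$ on $\Act(G,R)$ and on $\WM(G,R)$ are generically turbulent.
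\end{theorem}

\begin{proof}
Suppose that some conjugacy class is not meager. By Lemma~\ref{L-generic}(1) with $N=\Nb$, it contains an action $\alpha$ such that $\|[\alpha_{h_n}(a),b]\|_2\to0$ for all $a,b\in R$ along some infinite set $N'$. Every conjugate of $\alpha$ has the same property along the same set $N'$. The class is thus disjoint from the comeager set given by Lemma~\ref{L-generic}(2) for $N'$, a contradiction. Generic turbulence now follows from \cite[Thm.\ 5.11]{KLP}.
\end{proof}

\end{document}
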